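# Edge Coloring in Time $2^{\tilde O(n^{3/2})}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the chromatic index of an $n$-vertex simple graph deterministically in time $2^{n^{3/2}\operatorname{polylog} n}$. This settles the open problem of whether time $2^{o(n^2)}$ is possible. We also compress the problem to $\tilde O(n^{3/2})$ bits in polynomial time. Both results follow from a theorem on edge separators: a nearly regular weak expander constrains the coloring of the rest of the graph only through the parity of each color on its boundary.

## 1. Introduction

By Vizing's theorem, a simple graph of maximum degree $\Delta$ has chromatic index $\Delta$ or $\Delta+1$. Deciding which is the NP-hard problem Edge Coloring [8].

**Previous results.** For a graph with $n$ vertices and $m$ edges, the problem can be solved in time $2^m n^{O(1)}$ [3, 4]. Akmal and Koana [1] improved this to $2^{m-3n/5}n^{O(1)}$. On dense graphs these bounds are $2^{\Theta(n^2)}$. Kowalik and Socała [12] call it a "notorious open problem" to find or rule out a $2^{o(n^2)}$ algorithm. They prove that *List* Edge Coloring has none, assuming the Exponential Time Hypothesis (ETH). Chen, Folz and Shan [5] recently obtained polynomial time when $\Delta$ is at least about $n/4$.

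A second question, asked in [10] and again in [6], is whether any natural NP-hard problem on general graphs can be compressed in polynomial time to $O(n^{2-\varepsilon})$ bits.

**New results.** We answer both questions.

**Theorem 1.** *The chromatic index of an $n$-vertex simple graph can be computed deterministically in time $2^{O(n^{3/2}\log^{600}n)}$. In polynomial time, the input can be reduced to an equivalent instance, with $\tilde O(n^{3/2})$ bits, of a fixed problem in NP. If $\Delta\ge\sqrt n\log^{601}n$, these bounds improve to $2^{\tilde O(n)}$ time and $\tilde O(n)$ bits.*

Under ETH, this separates Edge Coloring from List Edge Coloring. The powers of the logarithm are not optimized. Whether time $2^{O(n)}$ is possible remains open.

To state the structural theorem, let $\delta_H(S)$ be the set of edges of $H$ with exactly one end in $S$. A graph $H$ on vertex set $V$ is a *$K$-expander* if $|\delta_H(S)|\ge K\min(|S|,|V\setminus S|)$ for all $S$. It is an *odd $K$-expander* if also, for every $x\in\{0,\pm1\}^V$, at least $K\|x\|_1$ edges $uv$ have $x_u+x_v\ne0$.

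Throughout, $N$ is sufficiently large and
$$L=\lceil\log_2N\rceil,\qquad \gamma=L^{-62},\qquad K_1=L^{1000}.$$
Let $G$ be a $D$-regular loopless multigraph with $D\geq 1$. A *piece* of $G$ is a simple subgraph with at most $N$ vertices and minimum degree at least $(1-\gamma)D$ that is either a bipartite $K_1$-expander or an odd $K_1$-expander.

**Theorem 2.** *Let $H_1,\dots,H_k$ be vertex-disjoint pieces of $G$. Then $G$ is $D$-edge-colorable if and only if $G-\bigcup_iE(H_i)$ has a proper $D$-edge-coloring in which every color is missing at an even number of vertices of each $H_i$.*

**The idea and related work.** Jansen and Nederlof [9] showed that small *edge* separators make vertex coloring easy, however many colors there are. At a separator one only needs a *representative* family of partial colorings, meaning a subfamily that has an extendable member whenever the whole family does. They find it by replacing the true compatibility relation with a simpler algebraic one that gives the same yes/no answers.

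Our argument for edge coloring has a similar shape. Their low-rank polynomial cannot be reused, because the two sides must now agree on the cut edges, so the compatibility matrix is an identity matrix. Our representatives are the colorings in which every color is spread evenly over the boundary. We reach them by Kempe swaps, which lists would forbid. Our simpler relation is the system of parity equations in Theorem 2. As in [9], the final cost is exponential in the number of separator edges, with a base independent of the number of colors.

Chen, Folz and Shan [5] also use double covers and parity conditions. Their extension theorem requires degrees linear in the order, and a boundary that is small compared with the expansion. We need sparse pieces whose boundary may exceed their expansion. Splitting into nearly bipartite regular graphs follows Ferber and Jain [7]. Lemma 6 is in the spirit of the improved Cheeger inequality [13]. Section 5 combines standard expander decomposition with Trevisan's removal of nearly bipartite sets [17].

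## 2. Tools

Graphs in this section are simple and have at most $N$ vertices, or $2N$ in Lemmas 6–8. Implied constants are absolute. "Whp" means with probability $1-N^{-\omega(1)}$, and we take union bounds over $N^{O(1)}$ events without comment.

We write $\Gamma(v)$ for a neighborhood, $b(S)=\sum_{v\in S}b_v$, and $\mathbf g$ for a standard Gaussian vector. For edge weights $f$, put $(\deg f)_v=\sum_{e\ni v}f_e$. We identify edge sets with their indicator vectors.

A 1-expander of minimum degree $d$ is $d/2$-edge-connected. Indeed, a nonempty set of size at most $d/2$ has $d/2$ leaving edges by simplicity, and expansion handles the remaining cuts.

### 2.1 Flows

Let $J$ be bipartite with sides $A,B$, and put $b\langle S\rangle=b(S\cap A)-b(S\cap B)$. Call $b$ *balanced* if $b\langle V(J)\rangle=0$. Edges inside $S$ cancel, so $(\deg f)\langle S\rangle$ is a signed sum of $f$ over $\delta_J(S)$. We use two standard facts about flows.

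- **(F1)** Given capacities $w\ge0$, there is $f$ with $\deg f=b$ and $|f_e|\le w_e$ if and only if $|b\langle S\rangle|\le w(\delta_J(S))$ for all $S$.
- **(F2)** If $0\le f\le1$ and $\deg f$ is integral, the fractional entries of $f$ can be rounded to $0$ or $1$ without changing $\deg f$.

Define $\|b\|_J=\min\{\|f\|_\infty:\deg f=b\}$. By (F1), this is the least $\mu$ such that $|b\langle S\rangle|\le\mu|\delta_J(S)|$ for all $S$. In a $K$-expander, every balanced $b$ has $\|b\|_J\le\|b\|_\infty/K$.

### 2.2 Sampling edges

**Lemma 3.** *Let $J$ be $\lambda$-edge-connected, let $\xi_e$ be independent Bernoulli$(p)$ variables, and fix numbers $a_{S,e}\in[-1,1]$. If $0<\zeta\le1$ and $\zeta^2p\lambda\ge L^2$, then whp, for all $S$,*
$$\Big|\sum_{e\in\delta_J(S)}a_{S,e}(\xi_e-p)\Big|\le\zeta p\,|\delta_J(S)|.$$

*Proof.* At most $N^{2(i+1)}$ cuts have size in $[i\lambda,(i+1)\lambda)$ [11]. By Bernstein's inequality, each fails with probability $O(e^{-iL^2/3})$. Sum over $i\ge1$. ∎

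**Lemma 4.** *Let $J$ be bipartite and $sL^{10}$-edge-connected, where $s\le N$ is a power of two. Let $b_1,\dots,b_s$ be integer vectors with sum $\deg E(J)$ and $\|b_i-b_j\|_J\le L^{-3}/s$ for all $i,j$. There are random sets $E_i^-\subseteq E_i^+$, each containing the edges independently at a rate in $[1/(2s),2/s]$, such that whp $E(J)$ has a partition into sets $E_i$ with $\deg E_i=b_i$ and $E_i^-\subseteq E_i\subseteq E_i^+$.*

*Proof.* Index the $b_i$ by binary strings of length $\log_2s$. Give each edge a random word of that length over $\{0,1,*\}$. All letters are independent, $*$ has probability $L^{-2}$, and $0,1$ are equally likely.

For a binary string $w$ of length $k$, let $E_w^-$ consist of the edges whose word starts with $w$. Define $E_w^+$ in the same way, treating $*$ as a wildcard. Both rates are $(1+o(1))2^{-k}$. Let $b_w$ be the sum of the $b_i$ with prefix $w$. Starting from $E(J)$, we construct sets $E_w$ between $E_w^-$ and $E_w^+$ with $\deg E_w=b_w$, using only the first $k$ letters.

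By Lemma 3, $E_w$ contains at least a $2^{-k-1}$ fraction of every cut of $J$. Also $\|b_{w0}-b_w/2\|_J\le2^{-k-2}L^{-3}$. Hence $\|b_{w0}-b_w/2\|_{E_w}\le L^{-3}$.

On $E_w$, set $x_e=1,0,\frac12$ when the next letter is $0,1,*$, respectively. Lemma 3 gives $\|\deg x-b_w/2\|_{E_w}\le L^{-3}$. It also shows that the $*$-edges contain at least an $L^{-2}/2$ fraction of every cut of $E_w$. By (F1), changing $x$ by at most $4/L$ on the $*$-edges achieves $\deg x=b_{w0}$. Round by (F2) to obtain $E_{w0}$, and put $E_{w1}=E_w\setminus E_{w0}$. ∎

### 2.3 Rounding

Banaszczyk's theorem [2] states that vectors of Euclidean norm at most $1/5$ have a signed sum in any given convex body of Gaussian measure at least $1/2$.

**Lemma 5.** *Let $\Phi$ be a seminorm with $\Pr[\Phi(\mathbf g)\le1]\ge2/3$. Let $a_i$, $i\in I$, be vectors of Euclidean norm $O(1)$.*

*(a) There are signs $\epsilon_i$ with $\Phi(\sum\epsilon_ia_i)=O(1)$.*

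*(b) If $y\in[0,1]^I$ has integer sum, there is a random $z\in\{0,1\}^I$ with $\mathbb Ez=y$ such that always $z(I)=y(I)$ and $\Phi(\sum(z_i-y_i)a_i)=O(1)$.*

*Proof.* For (a), apply Banaszczyk's theorem to the intersection of $\{\Phi\le1\}$ with a large ball.

For (b), round bit by bit as in [15]. Suppose all $y_i$ are multiples of $2^{-k}$, with $k\ge1$. An even number of them are odd multiples. Pair these up and apply (a) to the differences $a_i-a_{i'}$. Multiply all the signs by one uniformly random sign, and move each pair by $\pm2^{-k}(1,-1)$ accordingly. This preserves the sum and the expectation, and has error $O(2^{-k})$. Continue with $k-1,\dots,1$. General $y$ follows by compactness. ∎

### 2.4 Sampling vertices

Write $\mathcal E(x)=\sum_{uv\in E(J)}(x_u-x_v)^2$.

**Lemma 6.** *Let $J$ be a $K$-expander with degrees in $[\beta D,D]$. Suppose at most half the entries of $x$ are positive and at most half are negative. Then every set $Y$ of at most $D$ vertices satisfies*
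$$\sum_{v\in Y}x_v^2=O\Big(\frac{L}{\beta^2K}\Big)\mathcal E(x).$$

*Proof.* Treating the positive and negative parts separately, assume $x\ge0$. Put $k=\lceil\beta D/2\rceil$. Every vertex has at least $\beta D/2$ neighbors outside any set of fewer than $k$ vertices. Let $t_i$ be the $(ik)$-th largest entry of $x$, or $0$ if there is none.

Suppose $t_i>t_{i+1}$. Let $y$ be $x$ truncated to $[t_{i+1},t_i]$, and let $\bar y$ round each entry of $y$ to the nearer endpoint. Fewer than $k$ entries differ, so $\|y-\bar y\|_2^2\le2\mathcal E(y)/(\beta D)$. The set where $\bar y=t_i$ contains at least $ik$ vertices and at most half of all vertices. Therefore
$$Kik(t_i-t_{i+1})^2\le\mathcal E(\bar y)\le2\mathcal E(y)+4D\|y-\bar y\|_2^2\le10\,\mathcal E(y)/\beta .$$
The values $\mathcal E(y)$ for the different truncations sum to at most $\mathcal E(x)$. Thus $\sum_i i(t_i-t_{i+1})^2\le20\mathcal E(x)/(\beta^2KD)$. Cauchy–Schwarz gives $Dt_1^2=O(L/(\beta^2K))\mathcal E(x)$.

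Finally, $(x-t_1)_+$ has fewer than $k$ nonzero entries, so its squared norm is at most $2\mathcal E(x)/(\beta D)$. Since $K\le D$, the lemma follows. ∎

For a graph $J$ and $b\in\mathbb R^{V(J)}$, define
$$q_v(S)=\frac{|\Gamma(v)\cap S|\,|\Gamma(v)\setminus S|}{|\Gamma(v)|},\qquad
\kappa_J(b)=\max_{\emptyset\ne S\subsetneq V(J)}\frac{|\sum_vb_vq_v(S)|}{|\delta_J(S)|}.$$
The minimum of $|\Gamma(v)\cap S|$ and $|\Gamma(v)\setminus S|$ lies between $q_v(S)$ and $2q_v(S)$. In particular, $\sum_vq_v(S)\le2|\delta_J(S)|$.

**Lemma 7.** *For $J$ as in Lemma 6, whp $\kappa_J(\mathbf g)\le L^2/(\beta\sqrt K)$. The same bound holds for $\sum_i\epsilon_i(1_{u_i}-1_{v_i})$, where the vertices are distinct and the signs are independent and uniform.*

*Proof.* The quadratic form $Q_v(x)=\min_t\sum_{u\in\Gamma(v)}(x_u-t)^2$ satisfies $Q_v(1_S)=q_v(S)$ and $\sum_vQ_v\le2\mathcal E$. After subtracting a median from $x$, Lemma 6 gives $Q_v\le\lambda\mathcal E$ with $\lambda=O(L/(\beta^2K))$.

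Work modulo constant vectors, in a basis orthonormal for $\mathcal E$, and let $M_v$ be the matrix of $Q_v$. Then $\|\sum M_v^2\|\le2\lambda$ and $\kappa_J(b)\le\|\sum b_vM_v\|$. For symmetric $m\times m$ matrices and independent Gaussians or signs $\xi_i$, the matrix series inequality [18] states
$$\Pr\Big[\big\|\sum\xi_iM_i\big\|\ge\tau\Big]\le2m\exp\Big(-\frac{\tau^2}{2\|\sum M_i^2\|}\Big).$$
Take $\tau=L\sqrt\lambda$. For the second statement, use $(M-M')^2\preceq2M^2+2M'^2$. ∎

Let $J'$ be an induced subgraph of $J$. A *best extension* of $S'\subseteq V(J')$ is a set $S$ minimizing $|\delta_J(S)|$ subject to $S\cap V(J')=S'$. Each $v\notin V(J')$ is then on the same side as at least half its neighbors. Hence
$$v\text{ meets at most }2q_v(S)\text{ edges of }\delta_J(S).\tag{1}$$

Say that $J'$ *$\beta$-dominates* $J$ if $|\delta_{J'}(S')|\ge\beta|\delta_J(S)|$ for every $S'$ and its best extension $S$. Domination factors multiply along chains of subgraphs. If $J$ is a $K$-expander, then $J'$ is a $\beta K$-expander. If $J$ is bipartite and $b$ is supported on $V(J')$, then $\|b\|_{J'}\le\|b\|_J/\beta$.

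**Lemma 8.** *Let $I$ be an independent set of $J$, let $y\in[\beta,1]^I$ be extended by zero, and let $U\subseteq I$. If $\kappa_J(1_U-y)\le\beta/4$, then $J'=J-(I\setminus U)$ $(\beta/6)$-dominates $J$.*

*Proof.* By (1), $|\delta_J(S)|\le|\delta_{J'}(S')|+2\sum_{v\in I}q_v(S)$. Since $I$ is independent,
$$\beta\sum_{v\in I}q_v(S)\le\sum_{v\in U}q_v(S)+\tfrac\beta4|\delta_J(S)|\le|\delta_{J'}(S')|+\tfrac\beta4|\delta_J(S)|.$$
Combine the two inequalities. ∎

### 2.5 Kempe swaps

Let $H$ be a subgraph of a $D$-regular multigraph $G$, with vertex set $V$ and degree vector $d$. Given a proper $D$-edge-coloring of $G-E(H)$, let $V_c\subseteq V$ be the set of vertices missing color $c$. Then $\sum_c1_{V_c}=d$. Call the coloring *even* if every $|V_c|$ is even.

For colors $c\ne c'$, the ends of the maximal $(c,c')$-alternating paths are exactly the vertices of $V_c\triangle V_{c'}$. For such a path $P$, let $x_P$ be the restriction of $1_{V_c}-1_{V_{c'}}$ to its two ends. Thus $1_{V_c}-1_{V_{c'}}=\sum_Px_P$. Swapping the colors on $P$ negates $x_P$, preserves $1_{V_c}+1_{V_{c'}}$, and preserves evenness.

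## 3. Bipartite pieces

In this section put $\eta=L^{-60}$, $K=L^{200}$, $\varepsilon=L^{-16}$ and $r=L^{20}$.

**Proposition 9.** *Let $G$ be a $D$-regular multigraph with $D\ge K^2$. Let $H\subseteq G$ be a simple bipartite $K$-expander with at most $N$ vertices and minimum degree at least $(1-\eta)D$. If $G-E(H)$ has an even coloring, then $G$ is $D$-edge-colorable.*

We will divide the colors into small groups. After we color a few more edges, all colors of a group will be missing on the same vertex set. We then give each group a regular subgraph on that set and apply Kőnig's theorem.

Let $A,B$ be the sides of $H$. Call $T\subseteq V$ *$\theta$-thin* if every vertex has at most $\theta D$ neighbors in $T$, and $\sum_{v\in T}q_v(S)\le\theta|\delta_H(S)|$ for all $S$. Thinness parameters add under unions. By (1), if $S$ is a best extension of a subset of $V\setminus T$, then
$$\text{at most }2\theta|\delta_H(S)|\text{ edges of }\delta_H(S)\text{ touch }T.\tag{2}$$

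For $b\in\mathbb R^V$, define $(Wb)_u=\sum_{v\in\Gamma(u)}b_v/d_v$ and $f^b_{uv}=b_u/d_u+b_v/d_v$. Then
$$b=\deg f^b-Wb.\tag{3}$$
The rows and columns of $W$ have Euclidean norm at most $2/\sqrt D$. We use the seminorms
$$\rho(b)=\|b\|_\infty+\sqrt D\,\|Wb\|_\infty,\qquad
\alpha(b)=\max\Big\{\kappa_H(b),\ \max_v|b(\Gamma(v))|/D\Big\}.$$
If $b$ is balanced, then so is $Wb$, and (3) gives
$$\|b\|_H\le\frac{4\|b\|_\infty}{D}+\frac{\|Wb\|_\infty}{K}\le\frac{4\rho(b)}{K\sqrt D}.\tag{4}$$
Gaussian tail bounds and Lemma 7 show that whp $\rho(\mathbf g)\le L$ and $\alpha(\mathbf g)\le\eta/L^2$.

### Step 1. A representative coloring

We use Kempe swaps to make every vector $h_c=1_{V_c}-d/D$ balanced, with
$$\alpha(h_c)\le\eta,\qquad\|Wh_c\|_H\le\eta/D.\tag{5}$$

The integers $1_{V_c}\langle V\rangle$ are even and sum to $d\langle V\rangle=0$. Suppose the one for $c$ is positive and the one for $c'$ is negative. Since $x_P\langle V\rangle\in\{0,\pm2\}$, some path has $x_P\langle V\rangle=2$. Swapping it moves both integers toward zero by $2$. So we can make every $1_{V_c}$ balanced.

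Now take any two colors. Pair each path having $x_P\langle V\rangle=2$ with one having $x_P\langle V\rangle=-2$. This writes $1_{V_c}-1_{V_{c'}}$ as a sum of balanced vectors $x_i$ of norm at most $2$, whose signs we can choose separately by swapping. Apply Lemma 5(a) to the vectors $(x_i,\sqrt D\,Wx_i)$ with
$$\Phi(x,x')=\max\{L^2\alpha(x)/\eta,\ \rho(x')/L\}.$$
This replaces both $1_{V_c}$ and $1_{V_{c'}}$ by their average, up to an error $O(1)$ in the seminorm $\Psi(b)=\Phi(b,\sqrt D\,Wb)$.

We can do this for all pairs of a matching on the colors at once. Exact averaging along a uniformly random maximum matching at least halves, in expectation, the squared norm of a zero-sum vector in $\mathbb R^D$. This is because each pair is matched with probability at least $1/D$. Hence some $O(L)$ matchings have averaging matrices whose product has all entries within $N^{-10}$ of $1/D$.

Use these matchings in order. Initially $\Psi(1_{V_c})=O(N)$, and averaging does not increase the largest error. So at the end $\Psi(h_c)=O(L)$. With (4), this gives (5).

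Put $T_c=V\setminus V_c$. Since $1_{T_c}=(1-d/D)-h_c$, each $T_c$ is $3\eta$-thin. Each vertex lies in at most $\eta D$ of these sets.

### Step 2. Preparing the groups

Partition the colors uniformly at random into *groups* whose sizes lie in $[r,2r]$ and differ by at most one. Take the number of groups to be a power of two. Arrange them into $s$ *blocks* of $t$ groups each, where $t\in[L^5,2L^5)$ is a power of two. Then $R=D/s$ lies in $[rt,2rt]$.

For a group $g$, let $T_g=\bigcup_{c\in g}T_c$. This set is $\theta$-thin, where $\theta=6r\eta=o(\varepsilon^2)$. A given vertex lies in $L$ or more of the sets $T_g$ of a given block with probability at most $(2\eta R)^L$. Fix a partition for which this never happens.

Given $U_g\subseteq V\setminus T_g$, put $Z_g=T_g\cup U_g$ and $Y_g=V\setminus Z_g$. For $c\in g$, let $H_c$ be the graph on $V_c\cap Z_g$ consisting of the edges of $H[V_c\cap Z_g]$ with an end in $U_g$.

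**Claim.** *There is a random set $U_g$ that contains any given vertex with probability $O(\varepsilon)$, contains both ends of any given edge with probability $O(\varepsilon^2)$, and always satisfies the following.*

1. *$Z_g$ is $O(\varepsilon)$-thin.*
2. *$1_{Y_g}=\deg p_g$, where $\|p_g\|_\infty=O(1/D)$ and $p_g=(1+O(\varepsilon))/D$ on edges not touching $Z_g$.*
3. *For $c\in g$, the graph $H_c$ is $\Omega(\varepsilon D)$-edge-connected and has a fractional perfect matching with all weights $\Theta(1/(\varepsilon D))$.*

*Proof.* Write $T=T_g$ and $U=U_g$. Put $X_c=T\cap V_c$ and fix $c_0\in g$. By (2), $J_0=H-T$ $\frac12$-dominates $H$.

*Initial weights.* Give each edge of $J_0$ weight $\varepsilon'/D$. Let each vertex of $X_{c_0}$ spread weight $1$ equally over its edges to $V\setminus T$. Call this weighting $w$, and put $y=\deg w$.

Since $|E(J_0)|\ge D^2/4$, we can choose $\varepsilon'\in[\varepsilon,2\varepsilon]$ so that $y(A\setminus T)$ is an integer. Then $y(B\setminus T)$ is an integer too. On $T$ we have $y=1_{X_{c_0}}$, and elsewhere $\varepsilon/2\le y_v\le3\varepsilon$.

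*Rounding.* We round $y$ to a $0/1$ vector $z=1_{U\cup X_{c_0}}$, first on $A\setminus T$ and then on $B\setminus T$. When $v$ is rounded, multiply the current weights at $v$ by $z_v/y_v$. Let the *error* be the weighted degree vector minus the partly rounded vector $y$. Rounding $v$ changes the error by $(z_v-y_v)a_v$, where
$$a_v=y_v^{-1}\deg(\text{current weights on the edges at }v)-1_v .$$

In each round, let $\mu$ bound the norms $\|a_v\|_2$. Apply Lemma 5(b) to the vectors $(1_v,\sqrt D\,W1_v,a_v/\mu)$ with
$$\Phi(x,x',x'')=\max\{L^2\alpha(x)/\eta,\ L^2\kappa_J(x)/\eta,\ \rho(x')/L,\ \rho(x'')/L\}.$$
Here $J=J_0$ in the first round, and $J=J_1=J_0-(A\setminus U)$ in the second.

In the first round we may take $\mu=O(1/(\varepsilon\sqrt D))$. The resulting error $e$ has $\rho(e)=O(L/(\varepsilon\sqrt D))$. By the bound on $\alpha$, every vertex of $B$ has $\Theta(\varepsilon D)$ neighbors in $U$. By Lemma 8, $J_1$ $\Omega(\varepsilon)$-dominates $J_0$. Lemma 7 therefore gives $\kappa_{J_1}(\mathbf g)=O(L^2\varepsilon^{-3/2}K^{-1/2})\le\eta/L^2$ whp, as the second round requires.

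In the second round, $a_v$ has entry $e_v/y_v$ at $v$ and entries $O(1/(\varepsilon D))$ on $\Gamma(v)$. So we may take $\mu=O(L/(\varepsilon^2\sqrt D))$. Let $w'$ be the final weighting. Both side sums were preserved, so $z-y$ and $z-\deg w'$ are balanced. By (4),
$$\|z-\deg w'\|_H=O\Big(\frac{L^2}{\varepsilon^2KD}\Big)\le\frac\eta D,\qquad\|W(z-y)\|_H\le\frac\eta D.\tag{6}$$
Every vertex now has $\Theta(\varepsilon D)$ neighbors in $U$, and $H[U]$ $\Omega(\varepsilon^2)$-dominates $J_0$. Property 1 follows from $\alpha(z-y)\le\eta$. The probability bounds hold because each round has the prescribed marginals, conditional on the past.

*Property 2.* Put $b=h_{c_0}-(z-y)$. Then
$$1_{Y_g}=1_{V_{c_0}}-z=\deg(1/D-w+f^b)-Wb.$$
The entries of $b$ are $O(1)$ on $Z_g$ and $O(\varepsilon)$ elsewhere. By (5) and (6), $\|Wb\|_H\le2\eta/D$. This gives $p_g$.

*Property 3.* The graph $H[U]$ is a 1-expander, and every vertex has $\Theta(\varepsilon D)$ neighbors in $U$. This gives the connectivity.

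Let $x$ equal $w'$ on $H[U]$, and let each vertex of $X_c$ spread weight $1$ equally over its edges to $U$. All these weights are $\Theta(1/(\varepsilon D))$. The deficit $e_c=1_{U\cup X_c}-\deg x$ is supported on $U$. Put $b=h_c-h_{c_0}$, which is supported on $T$. Then
$$e_c=\deg(f^b+w'-x)+(z-\deg w'-Wb).$$
The weights $f^b+w'-x$ are $O(1/(\varepsilon D))$ and vanish on edges not touching $T$. The second summand has $\|\cdot\|_H\le3\eta/D$. Evaluating on best extensions and using (2) gives $\|e_c\|_{J_0}=O(\theta/(\varepsilon D))$. By domination,
$$\|e_c\|_{H[U]}=O\big(\theta/(\varepsilon^3D)\big)=o\big(1/(\varepsilon D)\big).$$
Adding a correction of this size to $x$ gives the required matching. ∎

### Step 3. Equalizing the missing sets

Choose the sets $U_g$ independently. Whp each vertex lies in at most $2L$ of the sets $Z_g$ of each block, since $t\varepsilon=o(1)$. Whp each edge lies in $O(\varepsilon^2D)$ of the graphs $H_c$. For the latter statement, use Chernoff's bound for the groups with both ends in $U_g$. The groups with an end in $T_g$ contribute at most $4r\eta D$ colors. Fix such an outcome.

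Independently, each edge selects at most one color. It selects each $c$ for which it lies in $H_c$ with probability $p=1/(L^2\varepsilon^2D)$. These probabilities sum to $O(L^{-2})$.

Restrict the fractional perfect matching of $H_c$ to the edges that selected $c$, and divide by $p$. Call the result $x'$. Lemma 3, with $\zeta=1/L$, shows that whp $|(1-\deg x')\langle S\rangle|\le x'(\delta_{H_c}(S))$ for all $S\subseteq V(H_c)$. By (F1), the selected edges support a fractional perfect matching. By (F2), they contain a perfect matching $M_c$ of $H_c$.

Color $M_c$ with $c$. Every color of a group $g$ is now missing exactly on $Y_g$. The uncolored graph $H'$ therefore has degree vector $\sum_g|g|1_{Y_g}$. It contains all edges that selected no color, so by Lemma 3 we may assume that it contains at least half of every cut of $H$. In particular, $H'$ is $D/8$-edge-connected.

### Step 4. Distributing edges to blocks

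For a block $\mathcal B$, put $b_{\mathcal B}=\sum_{g\in\mathcal B}|g|1_{Y_g}$. Each edge touches at most $4L$ of the sets $Z_g$ of the block, and the block has $R\pm t$ colors. By Property 2, on every edge,
$$\sum_{g\in\mathcal B}|g|p_g=\frac{R+O(t+\varepsilon R+Lr)}{D}=\frac{1+O(L^{-4})}{s}.$$
Hence $\|b_{\mathcal B}-b_{\mathcal B'}\|_{H'}=O(L^{-4}/s)$. Lemma 4 partitions $E(H')$ into sets $E_{\mathcal B}$ with degree vectors $b_{\mathcal B}$.

For each block, $Z=\bigcup_{g\in\mathcal B}Z_g$ is $\theta'$-thin, where $\theta'=L^{-10}$. Apply Chernoff's bound and Lemma 3, with $\zeta=\theta'$, to the samples $E_{\mathcal B}^\pm$. Using (2), we may assume:

- (i) Each vertex has $O(\theta'R)<r$ neighbors in $Z$ through $E_{\mathcal B}$.
- (ii) For every $S$, the set $E_{\mathcal B}$ contains at least $|\delta_H(S)|/(5s)$ edges of $\delta_H(S)$.
- (iii) If $S$ is a best extension in $H$ of a subset of $V\setminus Z$, at most $6\theta'|\delta_H(S)|/s$ edges of $E_{\mathcal B}\cap\delta_H(S)$ touch $Z$.

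### Step 5. Distributing edges to groups

Fix a block. Assign each edge of $E_{\mathcal B}$ inside $Z$ to a group $g\in\mathcal B$ such that $Y_g$ contains both its ends. Such a group exists because $t>4L$. By (i), this assigns fewer than $r$ edges at any vertex.

Next assign the remaining edges at each $v\in Z$, so that each group $g$ receives exactly $|g|1_{Y_g}(v)$ edges at $v$. This is possible because $\deg E_{\mathcal B}=b_{\mathcal B}$.

Let $F_g$ be the set of edges assigned to $g$. Let $J$ be the graph of unassigned edges on $V\setminus Z$, and put $b_g=|g|1_{Y_g}-\deg F_g$. These vectors vanish on $Z$ and sum to $\deg E(J)$.

Let $S$ be a best extension of $S'\subseteq V\setminus Z$. By (ii) and (iii), $|\delta_J(S')|\ge|\delta_H(S)|/(6s)$. Thus $J$ is $R/24$-edge-connected, and $R/24\ge tL^{10}$. Property 2, (2) and (iii) give
$$|(b_g-b_{g'})\langle S'\rangle|=O\Big(\frac{1+r\varepsilon}{D}+\frac{r\theta'}{D}+\frac{\theta'}{s}\Big)|\delta_H(S)|=O(\theta')\,|\delta_J(S')|.$$
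So $\|b_g-b_{g'}\|_J\le L^{-3}/t$, and Lemma 4 partitions $E(J)$ into sets with degree vectors $b_g$.

Together with $F_g$, each group has now received a $|g|$-regular bipartite graph on $Y_g$. By Kőnig's theorem, this graph can be properly colored with the colors of $g$. This proves Proposition 9. ∎

## 4. Odd pieces

The *double cover* $\tilde H$ of $H$ has vertices $(v,\pm)$. For each edge $uv$ it has the edges $(u,+)(v,-)$ and $(u,-)(v,+)$.

**Lemma 10.** *If $H$ is an odd $K$-expander, then $\tilde H$ is a $K/3$-expander. A set violating this conclusion yields, in polynomial time, a set or vector violating the hypothesis. Conversely, if $\tilde H$ is a $2K$-expander, then $H$ is an odd $K$-expander.*

*Proof.* Let $S\subseteq V(\tilde H)$ with $|S|\le|V(H)|$. Let $S_2$ be the set of vertices with both copies in $S$, and put $x_v=1_S(v,+)-1_S(v,-)$. Then $|S|=2|S_2|+\|x\|_1$. Every edge that lies in $\delta_H(S_2)$ or has $x_u+x_v\ne0$ has a copy in $\delta_{\tilde H}(S)$. This proves the first two statements.

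For the converse, apply expansion in $\tilde H$ to the sets $S_2\times\{\pm\}$ and $\{(v,x_v):x_v\ne0\}$. ∎

For $\sigma\in\{\pm1\}^V$, say that an edge $uv$ *crosses* $\sigma$ if $\sigma_u\ne\sigma_v$.

**Lemma 11.** *Let $H$ be a piece that is an odd $K_1$-expander. For uniformly random $\sigma$, whp the crossing edges form a spanning $\Omega(K_1)$-expander.*

*Proof.* Partition $V$ into four classes so as to maximize the number of edges between different classes. Let $H_0$ consist of these edges. Randomly permuting the classes on a set $S$ shows that $H_0$ contains at least $3/4$ of $\delta_H(S)$.

Given $x\in\{0,\pm1\}^V$, reassign the vertices with $x_v=1$ randomly to classes $1,2$, and those with $x_v=-1$ randomly to classes $3,4$. No edge of $H_0$ with $x_u+x_v=0$ is lost. Each edge of $H$ with $x_u+x_v\neq0$ joins different classes with probability at least $1/2$. By maximality, $H_0$ contains at least half of the latter edges. So $H_0$ is an odd $K_1/2$-expander with minimum degree at least $D/2$.

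Start from $\tilde H_0$ and process the four classes in turn. For each $v$ in the current class, keep $(v,\sigma_v)$ and delete the other copy. By Chernoff's bound, whp all degrees remain at least $D/8$. The copies of one class form an independent set. Lemmas 7 and 8, with $y=1/2$, show that whp each graph $\frac1{12}$-dominates the previous one. The last graph is isomorphic to the crossing subgraph of $H_0$. ∎

We also need a consequence of Tutte's factor theorem. For an edge set $F$, write $\nu_F(x)=\sum_{uv\in F}|x_u+x_v|$.

**Lemma 12.** *Let $(V,F)$ be 4-edge-connected, and let $f\in\mathbb Z^V$ have even sum. Suppose $|\langle f-\frac12\deg F,x\rangle|\le\nu_F(x)/4$ for all $x\in\{0,\pm1\}^V$. Then some subset of $F$ has degree vector $f$.*

*Proof.* Taking $x=1_v$ shows that $f\ge0$. By Tutte's theorem [19], it suffices to show that, for all disjoint $S,T$,
$$f(S)-f(T)+(\deg F)(T)-e(S,T)$$
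is at least the number of components $C$ of $(V,F)-S-T$ for which $f(C)+e(C,T)$ is odd. For $S=T=\emptyset$, that number is zero.

Otherwise put $x=1_S-1_T$. The displayed quantity equals $\nu_F(x)/2+\langle f-\frac12\deg F,x\rangle$, which is at least $\nu_F(x)/4$. Every component sends at least four edges to $S\cup T$, so there are at most $\nu_F(x)/4$ components. ∎

**Proposition 13.** *Let $H$ be a piece of a $D$-regular multigraph $G$. If $G-E(H)$ has an even coloring, then $G$ is $D$-edge-colorable.*

*Proof.* Expansion implies $D\ge K_1$. By Proposition 9, we may assume that $H$ is an odd $K_1$-expander. Let $s\in[L^{126},2L^{126})$ be a power of two. Write $\nu=\nu_{E(H)}$, so that $\nu(x)\ge K_1\|x\|_1$ for $x\in\{0,\pm1\}^V$.

*Splitting the colors.* Pair up the colors, with at most one left over, and put the two colors of each pair into different halves. Apply Lemma 5(a), with $\Phi=\|\cdot\|_\infty/L$, to the vectors $x_P$ of all pairs together. After the corresponding swaps, the sums of $1_{V_c}$ over the two halves differ by $O(L)$ in each coordinate. Recurse within each half.

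We obtain color sets $C_1,\dots,C_s$ of sizes $D/s\pm1$. The vectors $b_j=\sum_{c\in C_j}1_{V_c}$ have even sums and satisfy $\|b_j-d/s\|_\infty=O(L)$.

*Splitting the edges approximately.* Choose independent uniform $\sigma^1,\dots,\sigma^s\in\{\pm1\}^V$. Put $z^j_{uv}=\sigma^j_u\sigma^j_v$ and $\bar z=\frac1s\sum_jz^j$. Whp $\|\bar z\|_\infty\le\gamma$.

Independently place each edge $e$ of $H$ into one of the sets $E_1,\dots,E_s,R_1,\dots,R_s$, with
$$\Pr[e\in R_j]=\frac\gamma s,\qquad\Pr[e\in E_j]=\frac{1-\gamma-(1-2\gamma)(z^j_e-\bar z_e)}{s}.$$
These probabilities sum to one. The second is at least $1/(2s)$ if $e$ crosses $\sigma^j$, and lies in $[0,2\gamma/s]$ otherwise. Whp, for every $j$:

- (a) $(V,R_j)$ is 4-edge-connected, and $\nu_{R_j}(x)\ge\gamma\nu(x)/(2s)$ for all $x\in\{0,\pm1\}^V$.
- (b) The edges of $E_j$ crossing $\sigma^j$ form a spanning $L^{200}$-expander.
- (c) Every vertex meets $O(\gamma D/s)$ edges of $R_j$, and $O(\gamma D/s)$ edges of $E_j$ not crossing $\sigma^j$.

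These follow from Chernoff's bound and Lemma 11. In (a) and (b), there are at most $(2N)^k$ sets or vectors with support size $k$, and each relevant expectation is at least $L^{800}k$.

Take indices modulo $s$, and define
$$h^j=1_{E_j}+\tfrac12(1_{R_{j-1}}+1_{R_j})-1/s,\qquad e_j=b_j-d/s-\deg h^j.$$
We claim that whp
$$|\langle e_j,x\rangle|\le L^{-490}\nu(x)\quad\text{for all }x\in\{0,\pm1\}^V.\tag{7}$$

Let $\Pi$ be the orthogonal projection of $\mathbb R^{E(H)}$ onto $\{(x_u+x_v)_{uv}:x\in\mathbb R^V\}$. Then $|\langle\deg h^j,x\rangle|\le\|\Pi h^j\|_\infty\nu(x)$. Apply Lemma 6 in $\tilde H$ to the function $(v,\pm)\mapsto\pm x_v$. It shows that every $y$ in the image of $\Pi$ has $y_e^2=O(L/K_1)\|y\|_2^2$. Hence each row $a$ of $\Pi$ has $\|a\|_2^2=O(L/K_1)$.

By Hoeffding's inequality, whp $\langle a,h^j\rangle$ is within $L\|a\|_2$ of its mean conditional on the bipartitions. That mean is $-(1-2\gamma)\langle a,z^j-\bar z\rangle/s$. The Hanson–Wright inequality [16] gives
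$$\Pr\big[|\langle a,z^i\rangle|>\tau\|a\|_2\big]\le2e^{-\Omega(\tau)}\qquad(\tau\ge1).$$
Taking $\tau=L^2$ yields $\|\Pi h^j\|_\infty\le L^{-497}$ whp. Also $|\langle b_j-d/s,x\rangle|=O(L/K_1)\nu(x)$. This proves (7). Fix an outcome satisfying (a)–(c) and (7).

*Making the degrees exact.* We choose sets $F_j\subseteq R_j$, and put
$$H_j=E_j\cup F_j\cup(R_{j-1}\setminus F_{j-1}),\qquad\phi_j=\deg F_j-\tfrac12\deg R_j.$$
The sets $H_j$ partition $E(H)$, and $\deg H_j=b_j-e_j+\phi_j-\phi_{j-1}$.

By Lemma 12, first choose $F_0=F_s$ with $\|\phi_0\|_\infty\le1$. For $j=1,\dots,s-1$, we then require $\phi_j=\phi_{j-1}+e_j$. The required degree vector of $F_j$ is $b_j-\deg E_j-\deg(R_{j-1}\setminus F_{j-1})$, which is integral and has even sum. By (7) and (a),
$$|\langle\phi_j,x\rangle|\le(1/K_1+sL^{-490})\nu(x)\le\nu_{R_j}(x)/4.$$
So Lemma 12 supplies $F_j$. Thus $\deg H_j=b_j$ for $j<s$. The same holds for $j=s$, because $\sum_jb_j=d$.

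*Coloring.* Let $G_j$ consist of $H_j$ and the edges of $G-E(H)$ with colors in $C_j$. It is $|C_j|$-regular. Let $H_j'$ consist of the edges of $H_j$ crossing $\sigma^j$. By (b) and (c), $H_j'$ is a bipartite $L^{200}$-expander on $V$ with minimum degree $(1-O(\gamma))|C_j|$.

Each vertex of $V$ meets only $O(\gamma)|C_j|$ other edges of $G_j$. So we can color $H_j\setminus H_j'$ greedily from $C_j$. This preserves evenness. Since $|C_j|\ge L^{400}$ and $\gamma=o(L^{-60})$, Proposition 9 shows that $G_j$ is $|C_j|$-edge-colorable. The graphs $G_j$ partition the edges of $G$, which completes the proof. ∎

**Proof of Theorem 2.** In a coloring of $G$, the edges of $H_i$ with a given color cover an even number of vertices. This proves necessity.

For sufficiency, use induction on $k$. For each $i\ge2$ and each color $c$, pair up the vertices of $H_i$ missing $c$, and join each pair by a new edge of color $c$. Replacing $E(H_2),\dots,E(H_k)$ by these edges gives a $D$-regular multigraph. By Proposition 13, applied to $H_1$, it is $D$-edge-colorable. Deleting the new edges leaves a coloring of $G-\bigcup_{i\ge2}E(H_i)$ that satisfies the parity conditions for $H_2,\dots,H_k$. ∎

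## 5. The algorithm

We reduce to the following problem in NP.

> **Parity Edge Coloring.** Given a graph, an integer $\Delta$, and disjoint vertex sets $P_1,\dots,P_k$, is there a proper $\Delta$-edge-coloring in which every color is missing at an even number of vertices of each $P_i$?

This asks for a partition of the edges into $\Delta$ possibly empty matchings, each satisfying the parity conditions. If there are $h$ edges, dynamic programming over edge subsets solves it in time $3^h$ times a polynomial in $\Delta$ and the size of the graph.

Let the input graph $G_0$ have $n$ vertices and maximum degree $\Delta$. Small $n$ is handled by brute force. Put $N=n^2$. If $\Delta<\sqrt nL^{600}$, output $G_0$ with $k=0$. It has at most $n^{3/2}L^{600}$ edges. From now on assume $\Delta\ge\sqrt nL^{600}$.

**Lemma 14.** *In polynomial time we can construct a simple $\Delta$-regular graph $G\supseteq G_0$ with $O(n/\gamma)$ vertices that is $\Delta$-edge-colorable if and only if $G_0$ is.*

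*Proof.* Take two copies of $G_0$, and write $v'$ for the second copy of $v$. Put $\ell_v=\Delta-d_{G_0}(v)$. For each power of two $a\le\Delta$, divide the vertices with $a\le\ell_v<2a$ into batches of size $\lceil\gamma a/2\rceil$, allowing one smaller batch.

Give each batch its own vertices $x_1,\dots,x_m$ and $y_1,\dots,y_m$ on the two sides of a copy of $K_{\Delta,\Delta}$, where $m=\min(2a,\Delta)$. The values $m$ sum to at most $4n/\gamma+4\Delta$. First-fit packing into copies of $K_{\Delta,\Delta}$ therefore uses $O(n/\gamma)$ vertices.

For the $i$-th vertex $v$ of a batch and $j=1,\dots,\ell_v$, replace the edge $x_jy_{j+i}$ by the edges $x_jv$ and $y_{j+i}v'$. Indices are taken modulo $m$. The resulting graph $G$ is simple and $\Delta$-regular. Each vertex of a copy of $K_{\Delta,\Delta}$ loses at most $\gamma\Delta$ edges of that copy. Since $K_{\Delta,\Delta}$ is a $\Delta/2$-expander, what remains of each copy is a piece.

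If $G$ is colorable, so is $G_0$. Conversely, color both copies of $G_0$ identically. Process the vertices of each batch in order. Assign the $\ell_v$ colors missing at $v$ bijectively to the deleted edges belonging to $v$, keeping the deleted edges properly colored.

This is possible because fewer than $\gamma a/2$ vertices precede $v$. So each edge has at most $\gamma a\le\ell_v/2$ forbidden colors, and each color is forbidden on at most $\ell_v/2$ edges. Hall's theorem gives the bijection.

Give both replacement edges the color of their deleted edge. Every color is now missing at an even number of vertices of each piece, so Theorem 2 applies. ∎

**Lemma 15.** *In polynomial time we can find vertex-disjoint pieces of $G$ that contain all but $O(nL^{1127})$ of its edges.*

*Proof.* Put $K'=L^{1002}$. Starting from $G$, repeatedly apply the following operations to a nontrivial component $P$ of the remaining graph.

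1. Given $S$ with $|S|\le|V(P)|/2$ and $|\delta_P(S)|<K'|S|$, delete $\delta_P(S)$.
2. If $P$ is not bipartite, given $x\in\{0,\pm1\}^{V(P)}$ for which fewer than $K'\|x\|_1$ edges have $x_u+x_v\ne0$, delete these edges.
3. If a vertex of $P$ has degree below $(1-\gamma)\Delta$, delete all its edges.

Each operation deletes at least one edge. To find operations 1 and 2, use the Leighton–Rao algorithm [14]. In deterministic polynomial time, it finds a cut whose expansion is within a factor $O(L)$ of the minimum. Run it on $P$ if $P$ is bipartite, and on $\tilde P$ otherwise. By Lemma 10, we either find an operation or certify that $P$ is a bipartite or odd $K_1$-expander. So when the process stops, every nontrivial component is a piece.

Charge the edges deleted in operation 1 to the vertices of $S$. A vertex is charged at most $L$ times, because its component halves each time. Charge the edges deleted in operation 2 to the support of $x$. That support becomes a union of bipartite components, so a vertex is charged at most once. These two operations therefore delete at most
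$$M=K'(L+1)|V(G)|=O(nL^{1065})$$
edges.

Consider a vertex among the first $\lfloor\gamma\Delta/2\rfloor+1$ to undergo operation 3. Since $G$ is simple, it lost at most $\gamma\Delta/2$ edges through earlier uses of operation 3. So it lost more than $\gamma\Delta/2$ edges through operations 1 and 2. Hence there are at most $4M/(\gamma\Delta)$ such vertices.

This number is less than $\gamma\Delta/2$, since $(\gamma\Delta)^2\ge nL^{1076}$. Thus operation 3 is applied at most $4M/(\gamma\Delta)$ times in total. It deletes at most $4M/\gamma=O(nL^{1127})$ edges. ∎

**Proof of Theorem 1.** Output the graph $G-\bigcup_iE(H_i)$ and the sets $P_i=V(H_i)$, where the $H_i$ are the pieces from Lemma 15. By Lemma 14 and Theorem 2, this is a yes-instance of Parity Edge Coloring exactly when $G_0$ is $\Delta$-edge-colorable. It has $\tilde O(n)$ vertices and edges.

In both degree ranges, the output has $O(n^{3/2}\log^{600}n)$ vertices and edges. The dynamic program decides it in the stated time, and Vizing's theorem then determines the chromatic index. ∎
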